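\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}

\def\HH{{\mathbb H}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}
\def\cH{{\mathcal H}}\def\cW{{\mathcal W}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title{Horocycles and the chromatic number of the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of colours needed to colour the hyperbolic plane, so that points at distance exactly $d$ get different colours, has order $d/\log d$ as $d\to\infty$. In particular it is unbounded, which answers a question of Kahle and Kloeckner. The colour classes are not assumed to be measurable. The same order of growth holds in every non-compact symmetric space of rank one. The proof treats the circle of radius $d$ as a family of translations along horocycles.
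\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Amenable subgroups and distance graphs}

Let $\HH^2$ be the hyperbolic plane of curvature $-1$, and join two of its points by an edge when their distance is $d$. The hyperbolic Hadwiger--Nelson problem asks for the chromatic number of this graph. Since $\HH^2$ has no homotheties, the answer may depend on $d$, and Kahle \cite{Ka} and Kloeckner \cite{Kl} asked whether it remains bounded as $d\to\infty$. We will show that it does not, and determine its order of growth.

The tools are an invariant integral on a countable field, the spectral theorem for one abelian group, an entropy inequality for subsets of the line, and one oscillatory integral estimate. Spherical functions are not used. They apply only to measurable colourings, and the bound they give in \cite{DG} does not tend to infinity with $d$.

The starting point is the method by which Bowen and Nevo \cite{BN} prove pointwise ergodic theorems for $\mathrm{PSL}_2(\R)$. The horocyclic translation $n_t:z\mapsto z+t$ moves $i$ a distance $d$ when $t=2\sinh(d/2)$. They use this to write an average over a large annulus as an average of two-sided translates $g\,\eta\,g'$ of a measure $\eta$ on the group $N=\{n_t\}$, where $g,g'$ are rotations. One-dimensional theory is applied to each translate, and the automatic ergodicity of $N$ identifies the limit.

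We apply the same principle to a single circle, taking $g,g'$ to be dilations $z\mapsto yz$ instead of rotations. All the translates then lie in the affine group of the line. This has two consequences.

First, the affine group is amenable even as a discrete group. So an arbitrary colouring can be averaged into an invariant random colouring. The resulting action need not be continuous, but we show that averages over a circle see only its continuous part. This automatic continuity takes the place of automatic ergodicity, and it reduces the problem to measurable sets.

Second, a measurable set can be studied one horocycle at a time. A subset of the line of density $\alpha$ is, in a suitable sense, close to uniform at all but $O(\log(1/\alpha))$ scales around a typical point. Two points of a set avoiding the distance $d$, lying on one vertical geodesic, force non-uniformity at a scale determined by their heights. A typical point has about $\alpha d$ such partners, measured by length. This leads to $\alpha d=O(\log(1/\alpha))$.

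\subsection{Main results}

\begin{defn}
A subset of a metric space $X$ is {\bf independent} if no two of its points are at distance $d$. The {\bf chromatic number} $\chi(X,d)$ is the least number of independent sets that cover $X$. The {\bf independence ratio} $\iota(d)$ is the largest number $\alpha$ such that every finite $V\subset\HH^2$ has an independent subset with at least $\alpha|V|$ points.
\end{defn}

Clearly $\chi(\HH^2,d)\ge 1/\iota(d)$.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, as $d\to\infty$,
$$c\,\frac{d}{\log d}\ \le\ \frac1{\iota(d)}\ \le\ \chi(\HH^2,d)\ \le\ (1+o(1))\,\frac{d}{\log d}\,.$$
\end{thm}

The ordered pairs of points at distance $d$ form a $3$-manifold, on which $\mathrm{PSL}_2(\R)$ acts simply transitively. Call a Borel set $E\subset \HH^2$ {\bf almost independent} if $E\times E$ meets this manifold in a null set. The reduction to measurable sets is exact, and it holds for every distance.

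\begin{thm}\label{thm:transfer}
For every $d>0$, $\chi(\HH^2,d)$ is the least number of almost independent Borel sets that cover $\HH^2$.
\end{thm}

\begin{thm}\label{thm:rank1}
Let $X$ be a Riemannian symmetric space of non-compact type and rank one. There are $c_X,C_X>0$ such that $c_X\,d/\log d\le\chi(X,d)\le C_X\,d/\log d$ for all large $d$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The earlier lower bounds known to us are constants. One has $\chi(\HH^2,d)\ge4$ for all $d$ \cite{Kl}, and Exoo and Ismailescu \cite{EI} found a distance for which $5$ colours are needed. For measurable colourings and large $d$, DeCorte and Golubev \cite{DG} proved that $6$ are needed. The upper bounds of Kloeckner \cite{Kl} and of Parlier and Petit \cite{PP} are linear in $d$. Theorem \ref{thm:main} improves the order of both bounds.

\item The closest earlier result concerns trees. Bousquet, Esperet, Harutyunyan and de Joannis de Verclos \cite{BEHJ} showed that the distance-$d$ graph of a regular tree has chromatic number of order $d/\log d$ for even $d$. Our upper bound adapts their greedy colouring by blocks. Their lower bound does not pass to $\HH^2$, because a quasi-isometric embedding does not preserve an exact distance.

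\item Averages on a field that respect both addition and multiplication go back to Banach and to Agnew and Morse \cite{AM}. They were used in ergodic Ramsey theory by Bergelson and Moreira \cite{BM}, and by Bj\"orklund and Fish for patterns on hyperbolas. We also recall, without having been able to verify the reference, an announcement by OpenAI of a Euclidean analogue of Theorem \ref{thm:transfer}, obtained by projecting a random colouring to its continuous spectrum. We claim no priority for that general scheme. In the Euclidean plane the rotations belong to an amenable transitive group of isometries. Here they do not, and Proposition \ref{prop:auto} has to do without them.

\item Combining the curvature of the circle with a choice of good scales is the method of Bourgain \cite{Bo}. The use of negative Sobolev norms to find distances is as in Falconer \cite{Fa} and Mattila and Sj\"olin \cite{MS}. The recursion in Lemma \ref{lem:entropy} is the one for capacities on trees \cite{Ly}.

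\item The colouring that gives the upper bound is Borel, so the measurable chromatic number also has order $d/\log d$. We do not determine whether $\chi(\HH^2,d)\log d/d$ has a limit.
\end{enumerate}
\end{rem}

{\it Plan of the paper.} \S\ref{sec:prelim} fixes coordinates and collects standard facts. \S\ref{sec:transfer} proves automatic continuity and Theorem \ref{thm:transfer}. \S\ref{sec:plane} bounds the density of an almost independent set and constructs a colouring, which proves Theorem \ref{thm:main}. \S\ref{sec:rank1} treats the other spaces of rank one.

\section{Preliminaries}\label{sec:prelim}

\subsection{Circles in horocyclic coordinates}

We use the upper half plane, in which
\begin{equation}\label{eq:dist}
2\cosh\dist(x+iy,x'+iy')=\frac{(x-x')^2}{yy'}+\frac y{y'}+\frac{y'}y\,.
\end{equation}
Put $n_x(z)=z+x$ and $a_y(z)=yz$, so that $a_yn_xa_y^{-1}=n_{xy}$. The affine group $S=\{n_xa_y:x\in\R,\ y>0\}$ acts simply transitively by isometries. We identify $S$ with $\HH^2$ by $g\mapsto g(i)$.

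We also write $(x,u)$ for the point $x+ie^u$. For $E\subset\HH^2$, the set $E_u=\{x:(x,u)\in E\}$ is its trace on the horocycle at height $u$. Lebesgue measure on $\R$, and the measure $dx\,du$ on $\HH^2$, are denoted by $|\cdot|$. For $|u-u'|\le d$ and $e^{-d}\le y\le e^d$ define
\begin{gather*}
\Phi(u,u')=e^{(u+u')/2}\sqrt{2\cosh d-2\cosh(u-u')}\,,\\
\tau(y)=\Phi(0,\log y)=\sqrt{(e^d-y)(y-e^{-d})}\,,\qquad s(y)=n_{\tau(y)}a_y\,.
\end{gather*}
Solving (\ref{eq:dist}) for $x'-x$ gives the following lemma. The case $u=u'=0$ is the relation $t=2\sinh(d/2)$ of \cite{BN}.

\begin{lem}\label{lem:circle}
Let $g=(x,u)$ and $g'=(x',u')$ with $x\le x'$. The following are equivalent.
\begin{enumerate}
\item $\dist(g,g')=d$;
\item $|u-u'|\le d$ and $x'=x+\Phi(u,u')$;
\item $g^{-1}g'=s(y)$ for some $y\in[e^{-d},e^d]$.
\end{enumerate}
\end{lem}

Thus $(x,u,u')$ are smooth coordinates on the set of pairs at distance $d$ with $x<x'$. By Fubini's theorem, an almost independent set $E$ satisfies
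\begin{equation}\label{eq:indep}
\big|E_u\cap\big(E_{u'}-\Phi(u,u')\big)\big|=0\quad\text{for almost every $(u,u')$ with $|u-u'|<d$.}
\end{equation}

\subsection{Standard facts}

The de Bruijn--Erd\H os theorem \cite{dBE} says that a graph is $q$-colourable, for finite $q$, if all its finite subgraphs are. Together with induction on the number of vertices it gives:

\begin{lem}[Greedy colouring]\label{lem:greedy}
If every non-empty finite subgraph of a graph has a vertex of degree at most $q$, then the graph is $(q+1)$-colourable.
\end{lem}

Next is the one-dimensional case of H\"ormander's estimate \cite{Ho}.

\begin{lem}[Oscillatory integrals]\label{lem:osc}
Let $\phi$ be real and smooth on $[-1,2]^2$, with $\partial_v\partial_{v'}\phi\ge b>0$. For $\xi\ne0$ and $p,q\in L^2[0,1]$,
$$\Big|\int_0^1\!\!\int_0^1e^{2\pi i\xi\phi(v,v')}p(v)q(v')\,dv\,dv'\Big|\le C|\xi|^{-1/2}\|p\|_2\|q\|_2\,,$$
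where $C$ depends only on $b$ and on a bound for the $C^4$ norm of $\phi$.
\end{lem}

\begin{proof}
Insert a smooth cutoff in $v$, equal to $1$ on $[0,1]$ and supported in $(-1,2)$, and let $T$ be the resulting operator acting on $q$. Two integrations by parts in $v$ bound the kernel of $T^*T$ by $C(1+|\xi||v'-v''|)^{-2}$. Schur's test gives $\|T^*T\|\le C/|\xi|$.
\end{proof}

Fix a countable field $\F\subset\R$ which contains $e^d$ and the square roots of its positive elements. Let
$$\Gamma=\{n_xa_y:\ x,y\in\F,\ y>0\}.$$
This is a countable dense subgroup of $S$. It is solvable, hence amenable, and it contains $s(y)$ for every $y\in\F\cap[e^{-d},e^d]$.

\begin{lem}[Invariant integral]\label{lem:mean}
On the space of bounded functions on $\F$ with bounded support there is a positive linear functional $m$ such that
\begin{enumerate}
\item $m(\psi|_\F)=\int\psi$ for every compactly supported Riemann integrable $\psi$ on $\R$;
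\item $y\,m(\psi\circ g)=m(\psi)$ for all $\psi$ and all $g(t)=yt+x$ with $x,y\in\F$, $y>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The positive functionals satisfying (1) form a convex set, compact for pointwise convergence. It is non-empty, as it contains any ultrafilter limit of the Riemann sums $\frac1n\sum_j\psi(j/n)$. The group $\Gamma$ acts on it by the continuous affine maps $(gm)(\psi)=y\,m(\psi\circ g)$. By amenability there is a fixed point.
\end{proof}

For a bounded interval $I$ we write $\int_I^*\psi(t)\,dt=m(1_I\psi)$. This integral ignores finite sets, satisfies the Cauchy--Schwarz inequality, and obeys the usual rule for increasing affine substitutions with coefficients in $\F$. For a bounded function $\psi$ with values in a Hilbert space it is defined weakly. It then lies in the closed span of the values of $\psi$, commutes with bounded operators, and has norm at most $\int_I^*\|\psi(t)\|\,dt$.

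\section{From arbitrary colourings to measurable colourings}\label{sec:transfer}

\subsection{Automatic continuity of circle averages}

Let $\pi$ be a unitary representation of the discrete group $\Gamma$ on a Hilbert space $\cH$. Call $v\in\cH$ {\bf continuous} if $\pi(g)v\to v$ as $g\in\Gamma$ tends to the identity in $S$. The continuous vectors form a closed invariant subspace $\cH_c$.

\begin{prop}\label{prop:auto}
If $f\perp\cH_c$ and $I\subset(e^{-d},e^d)$ is a compact interval, then
$$Tf:=\int_I^*\pi(s(y))f\,\frac{dy}y=0 .$$
\end{prop}

\begin{proof}
Replacing $\cH$ by $\cH_c^\perp$, we may assume that $\cH_c=0$. Let $\cH_1$ be the set of $v$ with $\pi(n_x)v\to v$ as $x\to0$ in $\F$. It is closed and $\Gamma$-invariant.

Each vector has a spectral measure for the abelian group $\{n_x:x\in\F\}$, which lives on the compact dual $\widehat\F$ of the discrete group $(\F,+)$. Write $\cH_1^\perp=\cH_2\oplus\cH_3$, where the vectors of $\cH_2$ have spectral measure singular to the Haar probability measure $\lambda$ of $\widehat\F$, and those of $\cH_3$ have absolutely continuous spectral measure. Both subspaces are $\Gamma$-invariant, because $a_y$ acts on $\widehat\F$ by an automorphism, which preserves $\lambda$.

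The operator $T$ preserves each $\cH_i$, so we treat the three cases separately. Assume $\|f\|=1$ and put $L=\int_Idy/y$.

\medskip
{\it Case 1: $f\in\cH_1$.} For an interval $J$ with closure in $(0,\infty)$ and bounded, let $v_J=\int_J^*\pi(a_y)f\,dy/y\in\cH_1$. For positive $\eta\in\F$ we have $\pi(a_\eta)v_J=v_{\eta J}$, and $\|v_{\eta J}-v_J\|\le2|\log\eta|$. So $v_J$ is a continuous vector, and hence $v_J=0$.

For $v\in\cH_1$,
$$\langle Tf,v\rangle=\int_I^*\big\langle\pi(a_y)f,\ \pi(n_{-\tau(y)})v\big\rangle\,\frac{dy}y\,.$$
The function $y\mapsto\pi(n_{-\tau(y)})v$ is uniformly continuous on $I\cap\F$, so it is a uniform limit of step functions. As every $v_J$ vanishes, the integral is zero. Thus $Tf=0$.

\medskip
{\it Case 2: $f\in\cH_2$.} Let $v\in\cH_2$, let $x\in\F\setminus\{0\}$, and let $J$ be a bounded interval. The vector $w=\int_J^*\pi(n_{xy})v\,dy$ lies in $\cH_2$. Applying $\pi(n_b)$ to it translates $J$ by $b/x$, so $\|\pi(n_b)w-w\|\le2|b/x|\,\|v\|$. Hence $w\in\cH_1$, and so $w=0$. Approximating $1/y$ by step functions, we get
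\begin{equation}\label{eq:wild}
\int_I^*\pi(n_{xy})v\,\frac{dy}y=0\qquad(x\in\F\setminus\{0\}).
\end{equation}

Let $\epsilon>0$. The spectral measure $\sigma$ of $f$ is carried by a $\lambda$-null set. Approximate the indicator of this set by a trigonometric polynomial in $L^2(\sigma+\lambda)$. This gives a finite sum $P=\sum_xc_x\pi(n_x)$ with
$$\|Pf-f\|<\epsilon,\qquad\sum_x|c_x|^2<\epsilon^2.$$
Put $P_y=\sum_xc_x\pi(n_{xy})$, so that $\pi(s(y))P=P_y\,\pi(s(y))$. Then
$$|\langle\pi(s(y))f,v\rangle|\le\epsilon\|v\|+\|P_y^*v\|.$$
Expanding the square and using (\ref{eq:wild}) for the off-diagonal terms,
$$\int_I^*\|P_y^*v\|^2\,\frac{dy}y=L\|v\|^2\sum_x|c_x|^2\le L\epsilon^2\|v\|^2.$$
By Cauchy--Schwarz, $|\langle Tf,v\rangle|\le2L\epsilon\|v\|$. Thus $Tf=0$.

\medskip
{\it Case 3: $f\in\cH_3$.} This is where the curvature of the circle is used. Put $f_y=\pi(s(y))f$. Let $\eta\in\F$ be positive and different from $1$, and consider the open interval of those $y$ for which both $y$ and $\eta y$ lie in $(e^{-d},e^d)$. Suppose it is non-empty. On it,
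$$s(y)^{-1}s(\eta y)=n_{\kappa(y)}a_\eta,\qquad\kappa(y)=\frac{\tau(\eta y)-\tau(y)}y\,.$$
The function $\kappa$ is real analytic. At an endpoint of the interval exactly one of $\tau(y)$, $\tau(\eta y)$ vanishes, so $\kappa'$ is unbounded and $\kappa$ is not constant. Therefore $\kappa$ takes each value finitely often on any compact subinterval.

By the Riemann--Lebesgue lemma on $\widehat\F$, for each $\epsilon>0$ there are only finitely many $x\in\F$ with $|\langle\pi(n_x)\pi(a_\eta)f,f\rangle|>\epsilon$. It follows that
\begin{equation}\label{eq:orth}
|\langle f_{\eta y},f_y\rangle|\le\epsilon\quad\text{for all but finitely many $y\in\F$ in any compact subinterval.}
\end{equation}

Choose distinct $\eta_1,\dots,\eta_n\in\F$ with $|\log\eta_j|\le1/n$ and $\eta_jI\subset(e^{-d},e^d)$, and set $\bar f_y=\frac1n\sum_jf_{\eta_jy}$. By invariance of the integral, $Tf$ is within $2/n$ of $\int_I^*\bar f_y\,dy/y$. By (\ref{eq:orth}), $\int_I^*\|\bar f_y\|^2\,dy/y=L/n$. Hence $\|Tf\|\le2/n+L/\sqrt n$ for every $n$, and $Tf=0$.
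\end{proof}

\subsection{Invariant random colourings}

Let $\Omega_q$ be the set of maps $\omega:\Gamma\to\{0,1,\dots,q\}$ for which $\omega^{-1}(1),\dots,\omega^{-1}(q)$ are independent subsets of $\HH^2$. The value $0$ means uncoloured. This is a compact metrizable space, and $\Gamma$ acts on it by $(g\omega)(g')=\omega(g^{-1}g')$. We write $o$ for the identity of $\Gamma$.

\begin{prop}\label{prop:random}
Let $\mu$ be a $\Gamma$-invariant probability measure on $\Omega_q$, and let $\alpha=\mu\{\omega(o)\neq0\}$. There are sets $E^1(\omega),\dots,E^q(\omega)\subset\HH^2$, jointly Borel in $\omega$ and the point, such that
\begin{enumerate}
\item for $\mu$-almost every $\omega$, each $E^j(\omega)$ is almost independent;
\item every $z\in\HH^2$ lies in $\bigcup_jE^j(\omega)$ with probability at least $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi(g)f(\omega)=f(g^{-1}\omega)$ on $\cH=L^2(\mu)$, and let $\Pi$ be the orthogonal projection onto $\cH_c$. Constants are continuous vectors, so $\Pi$ preserves integrals. If $0\le f\le1$, then also $0\le\Pi f\le1$. Indeed, the truncation of $\operatorname{Re}\Pi f$ to $[0,1]$ is a Lipschitz function of $\Pi f$, so it lies in $\cH_c$, and it is at least as close to $f$ as $\Pi f$ is.

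Let $f^j$ be the indicator of $\{\omega(o)=j\}$, and let $h^j=\Pi f^j$. Then $h^j\ge0$, $\sum_jh^j\le1$ and $\int\sum_jh^j\,d\mu=\alpha$. As $h^j$ is continuous, the map $g\mapsto\pi(g)h^j$ extends from $\Gamma$ to a continuous map $g\mapsto h^j_g$ from $S$ to $L^2(\mu)$. The three properties just listed hold for the $h^j_g$, and $\langle h^j_{g'},h^j_g\rangle$ depends only on $g^{-1}g'$.

The function $\pi(g)f^j$ is the indicator of $\{\omega(g)=j\}$. So for $y\in\F\cap(e^{-d},e^d)$,
$$0=\langle\pi(s(y))f^j,f^j\rangle=\langle h^j_{s(y)},h^j\rangle+\big\langle\pi(s(y))(f^j-h^j),\,f^j-h^j\big\rangle.$$
Apply $\int_I^*\cdot\ dy/y$. The last term contributes nothing, by Proposition \ref{prop:auto}. The term before it is continuous in $y$, so its contribution is an ordinary integral. That term is also non-negative, so it vanishes for all $y\in[e^{-d},e^d]$. By Lemma \ref{lem:circle},
\begin{equation}\label{eq:disjoint}
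\langle h^j_z,h^j_{z'}\rangle=0\qquad\text{whenever }\dist(z,z')=d.
\end{equation}

There is a Borel function $H^j:\Omega_q\times\HH^2\to[0,1]$ with $H^j(\cdot,z)=h^j_z$ almost surely, for every $z$. To obtain it, choose countably valued Borel maps $z\mapsto z_n$ with $\|h^j_{z_n}-h^j_z\|_2\le2^{-n}$, and take $\limsup_nh^j_{z_n}(\omega)$. Let $E^j(\omega)=\{z:H^j(\omega,z)>0\}$. Integrating (\ref{eq:disjoint}) over the manifold of pairs gives (1). Since $\sum_jh^j_z$ is at most $1$ and has integral $\alpha$, we get (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Suppose $\HH^2$ is covered by $q$ independent sets. Then the nowhere vanishing $\omega\in\Omega_q$ form a non-empty compact invariant set. By amenability it carries an invariant probability measure. Proposition \ref{prop:random}, with $\alpha=1$, and Fubini's theorem give $q$ almost independent sets whose union is conull. Adding the remaining null set to one of them keeps it almost independent.

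Conversely, suppose $\HH^2$ is covered by $q$ almost independent sets $E^j$, and let $V\subset\HH^2$ be finite. For Haar almost every $g\in\mathrm{PSL}_2(\R)$, all the sets $gV\cap E^j$ are independent. So $V$ is $q$-colourable, and the de Bruijn--Erd\H os theorem applies.
\end{proof}

\section{The chromatic number of the hyperbolic plane}\label{sec:plane}

The lower bound in Theorem \ref{thm:main} will follow from this density estimate.

\begin{thm}\label{thm:density}
There is an absolute constant $C$ such that the following holds for all large $d$. Let $J=\lfloor d/2\rfloor$, let $R\ge20e^d$ be a power of $2$, and let $B=\{(x,u):0\le x<R,\ 0\le u<J\}$. Every almost independent set $E$ satisfies
$$\frac{|E\cap B|}{|B|}\le C\,\frac{\log d}d\,.$$
\end{thm}

\subsection{An entropy inequality on one horocycle}

For $g\in L^2[0,1]$, let $\Delta_kg$ be the difference between its conditional expectations on the dyadic intervals of lengths $2^{-k-1}$ and $2^{-k}$. Define
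$$\cW(g)=\sum_{k\ge0}(3/4)^k\,\|\Delta_kg\|_2^2\,.$$
We extend functions on $[0,1]$ by zero, and write $\widehat r(\xi)=\int r(x)e^{-2\pi ix\xi}dx$.

\begin{lem}\label{lem:sobolev}
Let $g\in L^2[0,1]$ have integral $1$, and put $r=g-1_{[0,1]}$. Then
$$\sup_{0\le t\le1}\Big|\int_0^tr\Big|\le\sqrt{3\,\cW(g)}\,,\qquad\int_\R|\widehat r(\xi)|^2\,|\xi|^{-1/2}\,d\xi\le C\,\cW(g).$$
\end{lem}

\begin{proof}
We have $r=\sum_k\Delta_kg$ in $L^2$. The primitive $G_k$ of $\Delta_kg$ vanishes on $2^{-k}\Z$. Hence
$$\|G_k\|_\infty\le2^{-k/2}\|\Delta_kg\|_2\,,\qquad\|G_k\|_2\le2^{-k}\|\Delta_kg\|_2\,.$$
The first claim follows by Cauchy--Schwarz, as $\sum_k(2/3)^k=3$. By H\"older's inequality and Plancherel's theorem,
$$\int|\widehat{\Delta_kg}|^2|\xi|^{-1/2}d\xi\le\|\Delta_kg\|_2^{3/2}\,\big(2\pi\|G_k\|_2\big)^{1/2}\le\sqrt{2\pi}\ 2^{-k/2}\|\Delta_kg\|_2^2\,.$$
The second claim follows by the triangle inequality and Cauchy--Schwarz, as $2^{-1/2}<3/4$.
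\end{proof}

\begin{defn}
Let $A\subset\R$ be measurable and let $I$ be a dyadic interval. Let $A^I\subset[0,1]$ be the image of $A\cap I$ under the increasing affine map that takes $I$ to the unit interval. A function is {\bf admissible} for $(A,I)$ if it has integral $1$ and is the product of $1_{A^I}$ and a non-negative dyadic step function. Put
$$D(A,I)=\frac{|A\cap I|}{|I|}\,,\qquad W(A,I)=\inf_{g\text{ admissible}}\cW(g),\qquad\delta(A,I)=\frac{W(A,I)}{1+W(A,I)}\,.$$
If $|A\cap I|=0$, we set $W=\infty$ and $\delta=1$.
\end{defn}

So $\delta(A,I)$ is small when $A\cap I$ carries a probability density that is weakly close to uniform. This can happen even when $D(A,I)$ is very small.

\begin{lem}\label{lem:entropy}
For every dyadic interval $I_*$ with $|A\cap I_*|>0$,
$$\sum_{I\subseteq I_*\ \mathrm{dyadic}}|A\cap I|\,\delta(A,I)\ \le\ 4\,|A\cap I_*|\,\log\frac1{D(A,I_*)}\,.$$
\end{lem}

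\begin{proof}
We omit $A$ from the notation, and ignore all intervals with $|A\cap I|=0$. The function $g=1_{A^I}/D(I)$ is admissible, and $1+\cW(g)\le\|g\|_2^2=1/D(I)$. Therefore
$$\Lambda(I):=|A\cap I|\,\log\frac1{D(I)(1+W(I))}\ \ge\ 0 .$$

Let $I_j$ run over the halves of $I$. Let $g_j$ be admissible for $I_j$, and let $p_j\ge0$ have sum $1$. Placing a rescaled copy of $2p_jg_j$ on the corresponding half of $[0,1]$ gives a function $g$ admissible for $I$, with
$$1+\cW(g)=2\sum_jp_j^2\Big(1+\frac34\cW(g_j)\Big).$$
Put $b_j=1+\frac34W(I_j)$, and take $p_j$ proportional to $1/b_j$. This gives $1+W(I)\le2/\sum_jb_j^{-1}$.

Let $q_j=|A\cap I_j|/|A\cap I|$. By concavity, $\log\sum_jb_j^{-1}\ge-\sum_jq_j\log(q_jb_j)$. Hence
$$\log(1+W(I))\le\sum_jq_j\log(2q_jb_j).$$
Here $2q_j=D(I_j)/D(I)$, and
$$b_j=(1+W(I_j))\big(1-\tfrac14\delta(I_j)\big)\le(1+W(I_j))\,e^{-\delta(I_j)/4}.$$
Substituting, and multiplying by $|A\cap I|$, we obtain
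$$\Lambda(I)\ge\sum_j\Big(\Lambda(I_j)+\frac14\,|A\cap I_j|\,\delta(I_j)\Big).$$
Iterating this and using $\Lambda\ge0$ gives $\sum_{I\subsetneq I_*}|A\cap I|\,\delta(I)\le4\Lambda(I_*)$. Finally $\log(1+W)\ge\delta$, so $4\Lambda(I_*)+|A\cap I_*|\,\delta(I_*)$ is at most the stated bound.
\end{proof}

\subsection{From horocycles to pairs at distance $d$}

For an integer $m\ge0$, let $\ell_m$ be the power of $2$ that satisfies
$$10\,e^{(d+m)/2}\le\ell_m<20\,e^{(d+m)/2}.$$
By Lemma \ref{lem:circle}, $\ell_{j+j'}$ is the scale at which horocycles of heights near $j$ and $j'$ interact.

\begin{prop}\label{prop:local}
There is an absolute constant $C_1$ such that the following holds for all large $d$. Let $E$ be almost independent, let $0\le j,j'<J$ be integers, and let $I$ be a dyadic interval of length $\ell_{j+j'}$. Then
$$\int_j^{j+1}\!\!\int_{j'}^{j'+1}|E_u\cap E_{u'}\cap I|\,du'\,du\ \le\ C_1\Big(\int_j^{j+1}+\int_{j'}^{j'+1}\Big)|E_u\cap I|\,\delta(E_u,I)\,du\,.$$
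\end{prop}

\begin{proof}
{\it The phase.} Let $\phi=\Phi/|I|$. With $u=j+v$ and $u'=j'+v'$,
$$\phi=\gamma\,e^{(v+v')/2}\big(1+e^{-2d}-2e^{-d}\cosh(u-u')\big)^{1/2},\qquad\tfrac1{20}<\gamma\le\tfrac1{10}\,.$$
Since $|j-j'|\le d/2$, the last factor is $1+O(e^{-d/2})$ in $C^4([-1,2]^2)$. So for large $d$, Lemma \ref{lem:osc} applies to $\phi$ with an absolute constant. Also $0<\phi<0.3$ for $v,v'\in[0,1]$.

\medskip
{\it Choice of densities.} Let $w_0=10^{-3}$ and $U=\{u\in[j,j+1]:W(E_u,I)<w_0\}$. Define $U'\subset[j',j'+1]$ in the same way. If $u\notin U$, then $\delta(E_u,I)\ge w_0/2$, and so
$$|E_u\cap E_{u'}\cap I|\le\frac2{w_0}\,|E_u\cap I|\,\delta(E_u,I).$$
The same holds with the roles exchanged when $u'\notin U'$. It remains to bound the integral over $U\times U'$.

Let $\epsilon>0$. For $u\in U\cup U'$, choose $g_u$ admissible for $(E_u,I)$ with
$$\cW(g_u)<\min\{w_0,\ W(E_u,I)+\epsilon\},$$
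and put $r_u=g_u-1_{[0,1]}$. As $\cW$ is continuous on $L^2$, it suffices to use step functions that are rational before normalization. These form a countable family, so $W(E_u,I)$ is measurable in $u$, and $g_u$ can be chosen measurably.

\medskip
{\it Use of independence.} By (\ref{eq:indep}), for almost every $(u,u')\in U\times U'$,
$$0=\int g_u(x)g_{u'}(x+\phi)\,dx=(1-\phi)+\int_0^{1-\phi}r_u+\int_\phi^1r_{u'}+\int r_u(x)r_{u'}(x+\phi)\,dx .$$
The first term on the right exceeds $0.7$. By Lemma \ref{lem:sobolev}, the next two are each less than $0.06$ in absolute value. Plancherel's theorem then gives
\begin{equation}\label{eq:neg}
-\int_\R\overline{\widehat r_u(\xi)}\ \widehat r_{u'}(\xi)\,e^{2\pi i\xi\phi(u,u')}\,d\xi\ \ge\ \frac12\,.
\end{equation}

Put $\theta(u)=D(E_u,I)^{1/2}$. Multiply (\ref{eq:neg}) by $\theta(u)\theta(u')$, integrate over $U\times U'$, and apply Lemma \ref{lem:osc} for each $\xi$. To justify Fubini's theorem, restrict first to the heights with $\|g_u\|_2\le n$, and let $n\to\infty$ at the end. Using Lemma \ref{lem:sobolev} in the second step, we get
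\begin{align*}
\int_U\theta\int_{U'}\theta
&\le C\int_\R|\xi|^{-1/2}\Big(\int_U\theta(u)^2|\widehat r_u(\xi)|^2du\Big)^{1/2}\Big(\int_{U'}\theta(u)^2|\widehat r_u(\xi)|^2du\Big)^{1/2}d\xi\\
&\le C'\Big(\int_U+\int_{U'}\Big)D(E_u,I)\,\big(W(E_u,I)+\epsilon\big)\,du\,.
\end{align*}
Let $\epsilon\to0$. On $U\cup U'$ we have $W\le2\delta$. Since $|E_u\cap E_{u'}\cap I|\le|I|\,\theta(u)\theta(u')$, multiplying by $|I|$ gives the required bound on $U\times U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We may assume that $E\subset B$. Put $\beta=|E|/|B|$ and $\beta_u=|E_u|/R$. For $j,j'<J$ we have $\ell_{j+j'}\le R$. Sum Proposition \ref{prop:local} over all $j,j'$ and all dyadic $I\subset[0,R)$ of length $\ell_{j+j'}$. The left sides add up to
$$\int_0^R\Big(\int_0^J1_E(x,u)\,du\Big)^2dx\ \ge\ R\,(\beta J)^2 .$$

The sequence $\ell_m$ is non-decreasing and $\ell_{m+2}>\ell_m$. So for fixed $j$, each dyadic interval occurs for at most two values of $j'$. By Lemma \ref{lem:entropy} and the concavity of $t\log(1/t)$, the right sides add up to at most
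$$4C_1\int_0^J\sum_{I\subseteq[0,R)}|E_u\cap I|\,\delta(E_u,I)\,du\le16C_1R\int_0^J\beta_u\log\frac1{\beta_u}\,du\le16C_1RJ\,\beta\log\frac1\beta\,.$$
If $\beta\le1/d$ there is nothing to prove. Otherwise $\beta J\le16C_1\log(1/\beta)\le16C_1\log d$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Choose finite sets $V_n\subset\Gamma$ with $|V_ng\,\triangle\,V_n|/|V_n|\to0$ for each $g\in\Gamma$. Let $\omega_n\in\Omega_1$ be the indicator of an independent subset of $V_n$ with at least $\iota(d)|V_n|$ points. Any weak$^*$ limit point $\mu$ of the measures
$$\frac1{|V_n|}\sum_{v\in V_n}\delta_{v^{-1}\omega_n}$$
is $\Gamma$-invariant, and $\mu\{\omega(o)=1\}\ge\iota(d)$. Proposition \ref{prop:random} gives a random almost independent set $E(\omega)$ for which the expectation of $|E(\omega)\cap B|$ is at least $\iota(d)|B|$. By Theorem \ref{thm:density}, $\iota(d)\le C\log d/d$.
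\end{proof}

\subsection{A colouring by horocyclic rectangles}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Let $d$ be large, and let $M\ge4$ be an even integer within $2$ of $d/(\log d)^2$. For $j\in\Z$, call $\{M^j\le y<M^{j+1}\}$ the $j$th row. Put $w_j=\frac12e^{d/2}M^j$. Cut the $j$th row into half-open rectangles, called tiles, at the points $x\in w_j(\Z+\frac12)$.

By (\ref{eq:dist}), two points of one tile satisfy $2\cosh\dist\le e^d/4+M+1<e^d$. So each tile is independent. Call two tiles adjacent if they contain points at distance $d$. It suffices to colour this graph of tiles.

We count the neighbours of a tile in its own row and in higher rows. The isometry $a_M$ preserves the tiling, so we may take the tile in row $0$. Let $x_0$ be the midpoint of its projection to the real axis. Suppose a point of this tile is at distance $d$ from a point $x'+iy'$ in row $j\ge0$. By (\ref{eq:dist}),
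$$j\le1+\frac d{\log M}\,,\qquad|x'-x_0|\le\rho_j:=2e^{d/2}M^{1+j/2}.$$
So row $j$ contains at most $2+2\rho_j/w_j=2+8M^{1-j/2}$ neighbours. It contains at most one unless $[x_0-\rho_j,x_0+\rho_j]$ contains a cut point of that row. In the latter case call $j$ exceptional.

Suppose $j<j'$ are both exceptional. As $M$ is even, the cut points of row $j'$ lie in $w_j\Z$, so they are at least $w_j/2$ away from those of row $j$. Hence $w_j/2\le2\rho_{j'}$, that is, $M^j\le16M^{1+j'/2}$. This gives $j'-6\ge2(j-6)$. So only $O(\log d)$ of the relevant rows are exceptional, and the total number of neighbours counted is at most
$$\frac d{\log M}+O(M+\log d)=(1+o(1))\,\frac d{\log d}\,.$$
In a finite set of tiles, this bounds the degree of any tile in the lowest row present. Lemma \ref{lem:greedy} completes the proof.
\end{proof}

\section{General symmetric spaces of rank one}\label{sec:rank1}

\subsection{Horospherical coordinates}

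Let $X$ be as in Theorem \ref{thm:rank1}. Rescaling its metric changes only the constants, so we may use the following standard model \cite{CDKR,ADY}. The horospherical group $N$ is abelian or of Heisenberg type. It has exponential coordinates $(V,Z)$ with $Z$ central, and $V$ is absent for real hyperbolic spaces. We have $X=N\times\R$. If $n^{-1}n'=(V,Z)$, then the distance $r$ between $(n,u)$ and $(n',u')$ satisfies
\begin{equation}\label{eq:DR}
4e^{u+u'}\cosh^2(r/2)=\big(e^u+e^{u'}+|V|^2/4\big)^2+|Z|^2 .
\end{equation}
The formula $\varrho(n,n')=(|V|^4/16+|Z|^2)^{1/4}$ defines a left-invariant metric on $N$ \cite{Cy}. Its balls of radius $t$ have Haar measure proportional to $t^Q$, for some $Q>0$. By (\ref{eq:DR}) there is a constant $C_0$ with
\begin{equation}\label{eq:coarse}
\big|\,r+u+u'-2\log\big(e^u+e^{u'}+\varrho(n,n')^2\big)\big|\le C_0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:rank1}}

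Take $V=0$ and $Z$ in a fixed line. Then (\ref{eq:DR}) reduces to (\ref{eq:dist}), so $X$ contains an isometric copy of $\HH^2$. The lower bound follows from Theorem \ref{thm:main}.

For the upper bound, put $L=Q^{-1}\log d$, and let the $j$th row be $\{jL\le u<(j+1)L\}$. Define $w_j>0$ by $w_j^2=b\,e^{d/2+jL}$, where $b=e^{-C_0/2}/8$. Choose a maximal $w_j$-separated subset of $(N,\varrho)$, and call its points centres. Partition $N$ into Borel cells, one for each centre and each within distance $w_j$ of its centre. This cuts the $j$th row into tiles. By (\ref{eq:coarse}), a tile has diameter at most $C_0+2\log(2e^L+4be^{d/2})$, which is less than $d$ for large $d$.

Below, $C$ denotes constants that depend only on $X$. Suppose $(n,u)$ in row $j$ is at distance $d$ from $(n',u')$ in row $j+k$, with $k\ge0$. Then (\ref{eq:coarse}) gives
$$k\le1+\frac{d+C_0}L\,,\qquad\varrho(n,n')^2\le e^{(d+C_0+u+u')/2}\le C\,w_{j+k}^2\,e^{(1-k/2)L}.$$
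So the centres of the two tiles are within $Cw_{j+k}(1+e^{(2-k)L/4})$ of each other. Comparing volumes, a tile in row $j$ has at most $C(1+e^{(2-k)L/4})^Q$ neighbours in row $j+k$. The sum over $k$ is at most
$$C\big(d/L+e^{QL/2}\big)=C\big(Q\,d/\log d+\sqrt d\,\big).$$
Lemma \ref{lem:greedy}, applied as in the plane, gives $\chi(X,d)\le C_X\,d/\log d$. \qed

\end{document}
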